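\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bl}{\mathbf{l}}
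\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[High genus asymptotics for hypergeometric tau functions]{High genus asymptotics for Kadomtsev--Petviashvili tau functions of hypergeometric type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the coefficients of hypergeometric tau functions, that is, the connected weighted double Hurwitz numbers, when the genus grows proportionally to the degree.

We determine these numbers up to a factor $1+o(1)$ for every weight that is a finite product of factors $1+uy$ and $(1-vy)^{-1}$ with $u,v>0$, and for two prescribed ramification profiles with bounded parts. The answer is a single formula, read off from a real node of the spectral curve of topological recursion.

The proof uses no recursion in the genus. It rests on a general large order theorem for positive systems of difference equations. Special cases include hypermaps and constellations with prescribed face degrees of both colors, and the monotone double Hurwitz numbers of the Harish-Chandra--Itzykson--Zuber integral.
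\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Weighted double Hurwitz numbers are well understood in each fixed genus. Bychkov, Dunin-Barkowski, Kazarian, and Shadrin~\cite{BDKS}, extending~\cite{ACEH}, proved topological recursion for them in a uniform way, and internal faces were added in~\cite{BCCG,BDKS2}. Much less is known when the genus grows linearly with the degree. That regime has been approached one model at a time, and asymptotic equivalents are available only for a few models with one face or one part (see Section~\ref{sec:history}).

In the present paper we show that the spectral curve governs this regime too, simultaneously for all positive rational weights and for both profiles. The main statements are the following:
\begin{itemize}
\item Theorem~\ref{thm:main} gives an asymptotic equivalent, with explicit constant, for an individual weighted double Hurwitz number of high genus.
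\item Theorem~\ref{thm:lattice} is the analytic core. It describes the large orders of the formal solution of a positive system of difference equations, and involves no integrability.
\item Section~\ref{sec:appl} contains applications, including a closed formula for monotone Hurwitz numbers.
\end{itemize}

\subsection{KP tau functions of hypergeometric type}
Fix a weight
\begin{equation}\label{eq:G}
G(y)=\prod_{c=1}^m(1+u_cy)^{e_c},\qquad e_c=\pm1,\quad e_cu_c>0,\quad m\ge1.
\end{equation}
The tau function of Orlov and Scherbin~\cite{OS}, with an extra shift $s$, is
\[
\tau(s)=\sum_\lambda \mathrm{s}_\lambda(p/\hbar)\,\mathrm{s}_\lambda(q/\hbar)\prod_{(i,j)\in\lambda}G\bigl(s+\hbar(j-i)\bigr).
\]
Here the Schur functions are written in the power sums $p_k$, $q_k$. Transposing $\lambda$ shows that $\tau$ is even in $\hbar$. The numbers we study are defined by
\[
\log\tau(0)=\sum_{g\ge0}\sum_{|\mu|=|\nu|}\hbar^{2g-2}H_g(\mu,\nu)\,p_\mu q_\nu .
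\]

\subsubsection{Combinatorial meaning}\label{sec:meaning}
Let $d=|\mu|=|\nu|$. By~\cite{GPH,BCCG}, $d!\,H_g(\mu,\nu)$ counts transitive factorizations of the identity in $S_d$ into a permutation of type $\mu$, a permutation of type $\nu$, and $m$ further factors. If $e_c=1$, the $c$-th factor is any permutation, with $d-l_c$ cycles. If $e_c=-1$, it is a monotone run of $l_c$ transpositions. The weight of a factorization is $\prod|u_c|^{l_c}$, and $\sum l_c=2g-2+\ell(\mu)+\ell(\nu)$.

\subsubsection{Spectral curve}
Fix finite non-empty sets $\cP,\cQ$ of allowed parts, and put
\[
P(z)=\sum_{j\in\cP}p_jz^j,\qquad Q(z)=\sum_{j\in\cQ}q_jz^j,\qquad \gamma=\gcd(\cP\cup\cQ).
\]
Since $H_g$ is symmetric in $\mu$ and $\nu$, we may and do assume $\deg P\le\deg Q$. We also assume that
\begin{equation}\label{eq:nondeg}
m>\frac1{\deg P}+\frac1{\deg Q}\qquad\text{if $G$ is a polynomial,}
\end{equation}
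since otherwise only genus zero occurs. Define polynomials $A_c$ in $z$ and $B_c$ in $z^{-1}$, with coefficients that are power series in $p,q$, by
\begin{equation}\label{eq:curve}
\begin{gathered}
A_c=1+u_c\bigl[P(L)/B_c\bigr]_{\ge0},\qquad B_c=1+u_c\bigl[Q(\bar L)/A_c\bigr]_{<0},\\
L=z\prod_c B_c^{e_c},\qquad \bar L=z^{-1}\prod_cA_c^{e_c}.
\end{gathered}
\end{equation}
The first bracket is expanded at $z=\infty$ and the second at $z=0$. The spectral curve is
\[
x(z)=-\log L(z),\qquad y(z)=(A_cB_c-1)/u_c,
\]
where $y$ does not depend on $c$. Up to notation this is the curve of~\cite{BCCG}. For $p=0$ it is the curve of~\cite{BDKS} in the coordinate $1/z$.

The series $R=\prod_cA_c(0)^{e_c}$ has non-negative coefficients. Let $\cU$ be the interior of the set of positive $(p,q)$ where it converges. The substitution $(p_j,q_j)\mapsto(\omega^jp_j,\omega^{-j}q_j)$ only rescales $z$, and we consider $\cU$ modulo this scaling. The invariant Laurent monomials in $p,q$ form a lattice $\Gamma$ of rank $r=|\cP|+|\cQ|-1$. We choose a basis $t=(t_1,\dots,t_r)$ of $\Gamma$ as coordinates on $\cU$.

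\subsubsection{The node}
For $t\in\cU$ consider the pairs $0<z_1<z_2$ with $y(z_1)=y(z_2)$ and $L(z_1)=L(z_2)$. We prove that there is one with the least ratio $z_2/z_1$, and we call it \emph{the node}. Put
\begin{equation}\label{eq:AB}
\cA=\int_{z_1}^{z_2}y\,dx,\qquad
\cB=\frac{\gamma}{(z_2-z_1)\sqrt{2\pi\bigl(x'(z_1)y'(z_2)-x'(z_2)y'(z_1)\bigr)}},
\end{equation}
and let $\Sigma$ be the Hessian of $-\log\cA$ in the variables $\log t_1,\dots,\log t_r$.

\subsection{Results of this paper}
\begin{definition}
Let $\varepsilon>0$. A triple $(g,\mu,\nu)$ with $|\mu|=|\nu|=d$ is \emph{$\varepsilon$-admissible} if
\begin{itemize}
\item the parts of $\mu$ lie in $\cP$, those of $\nu$ lie in $\cQ$, and each allowed part occurs at least $\varepsilon d$ times;
\item $\varepsilon d\le g\le d/\varepsilon$;
\item in the case of a polynomial $G$, $2g+\ell(\mu)+\ell(\nu)\le(m-\varepsilon)d$.
\end{itemize}
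\end{definition}
For a polynomial $G$ the number $H_g(\mu,\nu)$ vanishes unless $2g-2+\ell(\mu)+\ell(\nu)\le m(d-1)$. So the definition removes only a boundary layer from the possible range.

\begin{theorem}\label{thm:main}
On $\cU$ the node exists, $\cA$ and $\cB$ are positive, and $\Sigma$ is positive definite. For an $\varepsilon$-admissible triple the function $\cA^{2g}p_\mu q_\nu$ has a unique maximum point on $\cU$. With all quantities evaluated at that point,
\begin{equation}\label{eq:main}
H_g(\mu,\nu)=\bigl(1+o(1)\bigr)\,\frac{\cB}{\pi}\;
\frac{\Gamma\bigl(2g-\frac52\bigr)}{\cA^{2g-5/2}\;p_\mu q_\nu\;\sqrt{(4\pi g)^r\det\Sigma}}
\end{equation}
as $d\to\infty$, uniformly over $\varepsilon$-admissible triples.
\end{theorem}

\begin{remark}
We do not treat sublinear genus, unbounded parts, or weights with an exponential factor.
\end{remark}

The idea of the proof is as follows. The derivatives of $\log\tau$ are local expressions in the solution of a system of difference equations on $\Z$ with non-negative coefficients. We freeze this system outside an interval $[-N,N]$, which makes its solution holomorphic in $\hbar$, and we sum the changes as $N$ grows. Each change is exponentially small. It is created near the critical point, where the system becomes the Painlev\'e~I equation, and it reaches the origin along a WKB solution. Positivity controls all complex values of $\hbar$, $p$, and $q$.

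\subsection{Structure of the paper}
Section~\ref{sec:string} derives the difference equations and their algebraic properties. In Section~\ref{sec:statement} we state the large order theorem and review earlier work. Section~\ref{sec:proofs} contains its proof. In Section~\ref{sec:curve} we express the outcome through the spectral curve, prove Theorem~\ref{thm:main}, and give applications.

\section{String equations}\label{sec:string}

In this Section we lift~\eqref{eq:curve} to a system that holds in all genera. It generalizes the recursions for orthogonal polynomials of~\cite{BIZ} and has the form of a periodic dressing chain, cf.~\cite{VS}.

\subsection{The system}
All matrices are indexed by $\Z$, and $\Lambda$ is the shift, $\Lambda_{n,n+1}=1$. We write $X_{>0}$, $X_0$, $X_{<0}$ for the strictly upper, diagonal, and strictly lower parts of $X$. Let $\sigma$ be any diagonal matrix.

The unknowns are upper triangular matrices $A_c$ and lower unitriangular matrices $B_c$, $1\le c\le m$. Extend them by $A_{c+m}=\Lambda A_c\Lambda^{-1}$, $B_{c+m}=\Lambda B_c\Lambda^{-1}$, $e_{c+m}=e_c$, and put
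\[
L_c=B_{c+1}^{e_{c+1}}\cdots B_{c+m}^{e_{c+m}}\Lambda,\qquad
\bar L_c=\Lambda^{-1}A_{c+m}^{e_{c+m}}\cdots A_{c+1}^{e_{c+1}}.
\]
Let $(c',c'')=(c-1,c)$ if $e_c=1$, and $(c',c'')=(c,c-1)$ if $e_c=-1$. Then
\begin{equation}\label{eq:intertwine}
L_{c'}B_c=B_cL_{c''},\qquad A_c\bar L_{c'}=\bar L_{c''}A_c .
\end{equation}
With $P_c=B_c^{-1}P(L_{c'})$ and $Q_c=Q(\bar L_{c'})A_c^{-1}$, the \emph{string equations} are
\begin{equation}\label{eq:string}
(A_c)_{>0}=u_c(P_c)_{>0},\qquad B_c=(1+u_c\sigma)(A_c)_0^{-1}+u_c(Q_c)_{\le0}.
\end{equation}
Put $a_c=(A_c)_{>0}/u_c$, $b_c=(B_c)_{<0}/u_c$, and $a_c^{(0)}=(A_c)_0^{e_c}$. Then~\eqref{eq:string} reads
\begin{equation}\label{eq:positive}
a_c=(P_c)_{>0},\quad b_c=(Q_c)_{<0},\quad
a_c^{(0)}=\begin{cases}1+u_c\sigma+u_ca_c^{(0)}(Q_c)_0,&e_c=1,\\ 1+|u_c|\sigma a_c^{(0)}+|u_c|(Q_c)_0,&e_c=-1.\end{cases}
\end{equation}
The entries of $A_c^{e_c}$ and $B_c^{e_c}$ are polynomials with non-negative coefficients in these unknowns. For $e_c=1$ the inverse factors in $P_c$ and $Q_c$ cancel. Hence all right hand sides in~\eqref{eq:positive} are polynomials with non-negative coefficients, and iteration gives a unique solution in power series in $p,q,\sigma$.

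For $0\le c\le m$ let $Y_c=\sigma+P(L_c)_{>0}+Q(\bar L_c)_{\le0}$. Write $L,\bar L,Y$ for $L_0,\bar L_0,Y_0$, and define
\[
R_n=\prod_{c=1}^m(a_c^{(0)})_{nn},\qquad \Pi_n=P(L)_{nn},\qquad E_n=\sum_{i\le n<j}Y_{ij}Y_{ji}.
\]
Let $D=\sum jp_j\partial_{p_j}$ be the degree operator.

\begin{proposition}\label{prop:tau}
Let $\sigma_n=s+\hbar n$ and $\tau_n=\tau(\sigma_n)$. Then
\[
R_n=G(\sigma_n)\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2},\qquad
\Pi_n=Q(\bar L)_{nn}=\hbar D\log\frac{\tau_n}{\tau_{n-1}},\qquad
E_n=\hbar^2D^2\log\tau_n .
\]
For $s=\hbar=0$ the matrices $A_c,B_c$ are the solution of~\eqref{eq:curve} at $z=\Lambda$.
\end{proposition}

\begin{proof}
Let $\mathcal D$ be diagonal with $\Lambda\mathcal D\Lambda^{-1}=\mathcal D\,G(\sigma)$. For $0\le c\le m$ put
\[
\mathcal G_c=e^{\sum p_j\Lambda^j/j\hbar}\;\mathcal D\prod_{i\le c}(1+u_i\sigma)^{e_i}\;e^{\sum q_j\Lambda^{-j}/j\hbar}.
\]
Then $\mathcal G_m=\Lambda\mathcal G_0\Lambda^{-1}$. Over power series in $p,q$ there is a unique Gauss decomposition $\mathcal G_c=W_c^{-1}\bar W_c$, with $W_c$ lower unitriangular and $\bar W_c$ upper triangular. The Cauchy--Binet and Jacobi--Trudi formulas give $(\bar W_0)_{nn}=\mathcal D_{nn}\tau_n/\tau_{n-1}$, see~\cite{UT,OS}.

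Set $A_c=\bar W_{c''}\bar W_{c'}^{-1}$ and $B_c=W_{c'}W_{c''}^{-1}$. Then $L_c=W_c\Lambda W_c^{-1}$ and $\bar L_c=\bar W_c\Lambda^{-1}\bar W_c^{-1}$. Since $[\Lambda,\sigma]=\hbar\Lambda$,
\[
\mathcal G_{c''}=\bigl(1+u_c\sigma+u_cP(\Lambda)\bigr)\mathcal G_{c'}=\mathcal G_{c'}\bigl(1+u_c\sigma+u_cQ(\Lambda^{-1})\bigr).
\]
Therefore
\[
A_c=W_{c''}(1+u_c\sigma)W_{c'}^{-1}+u_cP_c,\qquad B_c=\bar W_{c'}(1+u_c\sigma)\bar W_{c''}^{-1}+u_cQ_c.
\]
Taking triangular parts gives~\eqref{eq:string}, and also $(A_c)_0=1+u_c\sigma+u_c(P_c)_0$. This proves the last claim. The formula for $R_n$ follows from $R_n=(\bar W_0)_{n+1,n+1}/(\bar W_0)_{nn}$.

Let $\bar D=\sum jq_j\partial_{q_j}$, which agrees with $D$ on diagonal entries. From $\hbar D\mathcal G_0=P(\Lambda)\mathcal G_0$ and $\hbar\bar D\mathcal G_0=\mathcal G_0Q(\Lambda^{-1})$ we obtain
\[
\hbar D\log(\bar W_0)_{nn}=P(L)_{nn}=Q(\bar L)_{nn},\qquad \hbar\bar DP(L)=[P(L),Q(\bar L)_{<0}].
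\]
The diagonal of the last identity is $\hbar D\Pi_n=E_n-E_{n-1}$. So $E_n-\hbar^2D^2\log\tau_n$ does not depend on $n$. This computation is valid when the ratios $G(\sigma_l)$ of consecutive entries of $\mathcal D$ are independent variables. In each degree the difference is then a translation invariant polynomial in finitely many of them, without constant term. Hence it is zero.
\end{proof}

\subsection{Commutation relations and the action}
\begin{lemma}\label{lem:comm}
For an arbitrary diagonal $\sigma$, every solution of~\eqref{eq:string} satisfies
\begin{gather}
B_cA_c=1+u_cY_{c'},\qquad A_cB_c=1+u_cY_{c''},\label{eq:dress}\\
[L,Y]=L\,(\sigma-\Lambda^{-1}\sigma\Lambda),\qquad [Y,\bar L]=(\sigma-\Lambda^{-1}\sigma\Lambda)\,\bar L.\label{eq:comm}
\end{gather}
Moreover, \eqref{eq:string} are the Euler--Lagrange equations of
\[
\mathcal S=\sum_{c=1}^m\frac{e_c}{u_c}\operatorname{tr}\bigl(A_cB_c-(1+u_c\sigma)\log(A_c)_0\bigr)-\sum_j\frac1j\operatorname{tr}\bigl(p_jL^j+q_j\bar L^j\bigr)
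\]
for finitely supported variations, and $\partial\mathcal S/\partial\sigma_n=-\log R_n$.
\end{lemma}

\begin{proof}
The matrix $A_c-u_cP_c$ is lower triangular. The matrix $B_c-u_cQ_c$ is upper triangular, with diagonal $(1+u_c\sigma)(A_c)_0^{-1}$. Multiply the first by $B_c$ and the second by $A_c$, on either side, and use~\eqref{eq:intertwine}. This gives the parts $>0$ and $\le0$ of~\eqref{eq:dress}.

Hence $Y_{c'}B_c=B_cY_{c''}$ and $A_cY_{c'}=Y_{c''}A_c$. Chaining these relations and using $\Lambda^{-1}Y_m\Lambda=Y-\sigma+\Lambda^{-1}\sigma\Lambda$, we get~\eqref{eq:comm}. Finally, the variation of the second sum in $\mathcal S$ is $\sum_ce_c\operatorname{tr}(P_c\,\delta B_c+Q_c\,\delta A_c)$.
\end{proof}

When $\sigma\equiv s$ is constant, all matrices are functions of $z=\Lambda$. Then $Y$ is a Laurent polynomial $y(z)$ with non-negative coefficients, and $L\bar L=G(y)$.

\subsection{Irreducibility and aperiodicity}
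Let $a_c^{(k)}$ and $b_c^{(l)}$ denote the $k$-th upper diagonal of $a_c$ and the $l$-th lower diagonal of $b_c$. We discard the diagonals that vanish identically. We substitute the constants $a_c^{(\deg P)}=p_{\deg P}$, and we set aside those $b_c^{(l)}$ that occur in no right hand side. The remaining unknowns form the \emph{core}. Since $\Gamma$ is a direct summand of the lattice of all monomials, we can fix the scaling so that each $p_j$ and $q_j$ is a Laurent monomial in $t$.

\begin{proposition}\label{prop:core}
The non-zero diagonals are those with $k,l\in\gamma\Z$, $k\le\deg P$, $l\le\deg Q$. The dependency graph of the core is strongly connected, also for $\sigma=0$, and the core system is not affine. For $\sigma\equiv s$, the differences of the exponents of the monomials $s^at^\alpha$ in any core unknown generate $\Z^{1+r}$.
\end{proposition}

\begin{proof}
\emph{Offsets.} The $j$-th summand of $P_c$ contains at least $j-1$ factors $B^e$. So the positive offsets $k$ that occur in $a_c$ are the positive numbers obtained from elements of $\cP$ by subtracting offsets $l$ that occur in $b$. The symmetric statement holds for $b_c$, and neither set depends on $c$. As in Euclid's algorithm, the least offsets of the two kinds are equal and divide all offsets. So they equal $\gamma$, and the first claim follows.

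\emph{Dependence.} Let $\kappa=\deg Q$. The top summand of $Q_c$ contains $\kappa-e_c$ factors $A^e$ of color $c$ and $\kappa$ factors of each other color. Each factor can supply the offset $0$, through $a^{(0)}$, or any offset of $a$. Filling up the required total offset with copies of $\gamma$, we find:
\begin{enumerate}[(i)]
\item each $b_c^{(l)}$ depends on some $a^{(0)}$;
\item each $a_c^{(k)}$ occurs in the equation for some $a^{(0)}$;
\item $a_c^{(0)}$ depends on $a_{c_1}^{(0)}$ for all $c_1\ne c$.
\end{enumerate}
Under~\eqref{eq:nondeg} there are only two cases with too few factors for this. If $G$ is linear and $\gamma=1$, then $\kappa\ge3$ and $\deg P\ge2$, and we replace two offsets $1$ by one offset $2$. If $m=2$, $\kappa=1$, and $e_c=1$, then $e_{c_1}=-1$, and every entry of $A_{c_1}^{-1}$ is divisible by an entry of $a_{c_1}^{(0)}$.

Each $a_c^{(k)}$ with $0<k<\deg P$ depends on some $b^{(\gamma)}$, and the $b$'s occur only in the equations for these unknowns. So the core is strongly connected. The same count shows that $(Q_c)_0$ involves a core unknown, and for $e_c=-1$ it has a monomial with two factors $a_c^{(0)}$. Hence the system is not affine.

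\emph{Exponents.} Each $a_c^{(0)}$ contains the monomials $1$ and $s$. Let $\Gamma'\subset\Gamma$ be generated by the $t$-monomials of these series. By strong connectivity it suffices to show that $\Gamma'=\Gamma$. Now $\log(R_n/G(\sigma_n))$ is the second difference of $\log\tau$ in $s$. So $\Gamma'$ contains each $p_\mu q_\nu$ whose coefficient in $\log\tau(s)$ is not affine in $s$.

In that coefficient, each factorization of Section~\ref{sec:meaning} contributes $(1+u_cs)^{d-l_c}$ if $e_c=1$, and a negative power of $1+u_cs$ if $e_c=-1$. If $G$ is not linear, one transitive factorization therefore suffices, and one exists for all $\mu,\nu$. Indeed, we can take a $d$-cycle as one of two free permutations, or insert each $(i-1,i)$ twice in a monotone run.

If $G$ is linear and $\ell(\mu)+\ell(\nu)\le d$, there is a connected bipartite multigraph with degrees $\mu,\nu$. It contains a cycle, so it has an embedding with at least two faces, and this suffices. By~\eqref{eq:nondeg} such pairs fill an open cone, so they generate $\Gamma$.
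\end{proof}

\section{Large order behavior: statements and discussion}\label{sec:statement}

We now forget the origin of the string equations and keep only their positivity.

\subsection{Positive lattice systems}
Consider a system for vectors $U_n$, $n\in\Z$,
\begin{equation}\label{eq:system}
U_n=\Phi(\sigma_{n-J},\dots,\sigma_{n+J};\,U_{n-J},\dots,U_{n+J}).
\end{equation}
Here $\Phi$ is polynomial, and its coefficients are Laurent polynomials in $t_1,\dots,t_r$ with non-negative coefficients. Iteration from $U=0$ gives a sum over finite labeled trees, as in~\cite{BDG}. We denote it by $U[\sigma]$, and by $U(s)$ if $\sigma\equiv s$. We assume that in any product of components of $U(s)$ each monomial $s^at^\alpha$ receives finitely many contributions.

Let $m_j(s)=\partial\Phi/\partial U_{n+j}$ at the constant solution, and let $M(s,\xi)=\sum_je^{j\xi}m_j(s)$. For positive parameters and real $\xi$, let $\rho(s,\xi)$ be the spectral radius of $M$. Let $\cU$ be the set of positive $t$ for which $U(0)$ converges and $\rho(0,0)<1$. For $t\in\cU$ let $s_c=s_c(t)>0$ be the radius of convergence of $U(s)$.

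\begin{definition}\label{def:assump}
The system is \emph{regular} if $\cU\neq\emptyset$ and:
\begin{enumerate}[(A1)]
\item $U(0)$ is positive, $M(0,0)$ is irreducible, and $\Phi$ depends on $\sigma$ and is not affine in $U$;
\item in each component of $U(s)$ the differences of the exponents generate $\Z^{1+r}$;
\item for $t\in\cU$ and $0\le s<s_c$, the equation $\rho(s,\xi)=1$ has two opposite roots $\pm\xi(s)$, with $\xi(s)>0$.
\end{enumerate}
\end{definition}

\subsubsection{The critical point}
We use the Drmota--Lalley--Woods theorem, see~\cite[Section~2.2.5]{Dr}, in the following form. Under (A1), $s_c$ is finite, $\rho(s,0)<1$ for $0\le s<s_c$, and $\rho(s_c,0)=1$. The function $s_c(t)$ is holomorphic near $\cU$. Near the critical point $U$ is holomorphic in $t$ and $\sqrt\zeta$, where $\zeta=s_c(t)-s$, and
\begin{equation}\label{eq:sqrt}
U(s)=U_c-\bb\sqrt\zeta+O(\zeta),\qquad 1-\rho(s,0)\asymp\sqrt\zeta .
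\end{equation}
Here $\bb$ is a positive eigenvector of $M(s_c,0)$.

The function $\log\rho$ is convex in $\xi$. Its second derivative is positive unless it is affine, and (A3) excludes that. Letting $s\to s_c$ in (A3), we get $\xi(s)\to0$ and $\rho_\xi(s_c,0)=0$, where subscripts denote derivatives. Hence $\xi$ is holomorphic in $t$ and $\zeta^{1/4}$, and
\begin{equation}\label{eq:xi}
\xi(s)=c_0\,\zeta^{1/4}\bigl(1+O(\zeta^{1/4})\bigr),\qquad c_0>0.
\end{equation}
Let $\br$ and $\bl$ be the right and left Perron vectors of $M(s,\xi)$, with $\bl\br=1$.

\subsubsection{WKB solutions}
Let $\sigma_n=\hbar n=s$. Then $U(s)+\hbar U_1(s)$ solves~\eqref{eq:system} modulo $\hbar^2$ if
\[
(1-M(s,0))\,U_1=M_\xi(s,0)\,U'(s)+\sum\nolimits_jj\,\partial\Phi/\partial\sigma_{n+j}.
\]
Since $\bl M_\xi\bb=\rho_\xi\,\bl\bb=0$ at the critical point, $U_1=O(\zeta^{-1/2})$. The linearization along this solution is $\sum_j(m_j+\hbar m_j^{(1)})\Lambda^j$ modulo $\hbar^2$, with $m_j^{(1)}=O(\zeta^{-1/2})$. Put
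\[
\cA(s)=\int_s^{s_c}\xi(s')\,ds',\qquad \Psi_n=e^{-\cA(s)/\hbar}\bigl(\bv(s)+\hbar\bv_1(s)\bigr).
\]
With all matrices taken at $\xi=\xi(s)$, we require $\bv=a(s)\br$ and
\begin{equation}\label{eq:transport}
(1-M)\bv_1=M_\xi\bv'+\tfrac12\xi'M_{\xi\xi}\bv+\sum\nolimits_je^{j\xi}m_j^{(1)}\bv,\qquad \bl\bv_1=0.
\end{equation}
We have $\bl M_\xi\br=\rho_\xi$ and $\bl M_{\xi\xi}\br+2\bl M_\xi\br_\xi=\rho_{\xi\xi}+O(\rho_\xi)$. So the solvability condition of~\eqref{eq:transport} is a linear equation of the form $a'/a=-\xi'/2\xi+O(\zeta^{-3/4})$. We fix its solution by
\begin{equation}\label{eq:norm}
\bv\sim\xi^{-1/2}\,\bb\qquad\text{as }s\to s_c .
\end{equation}
Then $\bv=O(\zeta^{-1/8})$ and $\bv_1=O(\zeta^{-9/8})$, and each derivative costs a factor $\zeta^{-1}$. By Taylor's formula $\Psi$ solves the linearized equation with relative error $O(\hbar^2\zeta^{-2})$, as long as $|\zeta|\ge|\hbar|^{4/5}$.

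Write $\bv_+=\bv$, and let $\bv_-$ be the same vector for the system reflected by $n\mapsto-n$. It gives a WKB solution $e^{\cA(s)/\hbar}(\bv_-+O(\hbar))$ of the original linearized system.

\subsection{The main statement}
An \emph{observable} $f$ is a polynomial in finitely many $\sigma_j$ and $U_j$, whose coefficients are real Laurent polynomials in $t$. Let $f_{k,\alpha}$ be the coefficient of $\hbar^kt^\alpha$ in its value on the formal solution with $\sigma_n=\hbar n$. With all quantities taken at $s=0$, put
\[
\beta_\pm(f)=\sqrt{\frac3{2\pi}}\;\sum_je^{\pm j\xi}\,\frac{\partial f}{\partial U_j}\,\bv_\pm .
\]
Write $\cA$ for $\cA(0)$, regarded as a function of $t$. Let $\partial$ be the gradient in $\log t$, and let $\Sigma=-\partial^2\log\cA$.

\begin{theorem}\label{thm:lattice}
For a regular system $\Sigma$ is positive definite on $\cU$. Let $t$ stay in a compact subset of $\cU$, let $k\to\infty$, and let $\alpha+k\,\partial\log\cA=o(\sqrt k)$. Then
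\[
f_{k,\alpha}=\frac{\beta_+(f)+(-1)^k\beta_-(f)+o(1)}{2\pi}\;
\frac{\Gamma\bigl(k-\frac12\bigr)}{\cA^{k-1/2}\,t^\alpha\sqrt{(2\pi k)^r\det\Sigma}} .
\]
\end{theorem}

\subsection{High genus asymptotics: historical remarks}\label{sec:history}
For fixed genus, the asymptotics in the degree go back to Bender and Canfield~\cite{BC}; constellations are treated in~\cite{Ch}. For fixed degree and large genus see~\cite{DYZ,ALR}. Louf and Teyssier~\cite{LT} obtained equivalents for classical double Hurwitz numbers when $2g/d-\log d\to\infty$.

In the linear regime, Budzinski and Louf counted triangulations~\cite{BL1} and bipartite maps with prescribed face degrees~\cite{BL2} up to subexponential factors. Equivalents are known for unicellular maps~\cite{ACCR,EFLW} and for one-part monotone Hurwitz numbers~\cite{BaL}. These results use a bijection or a linear recurrence special to the model.

In physics it is expected that the large genus behavior of the free energy is governed by an instanton sitting at a node of the spectral curve~\cite{Da,KK}. The expressions~\eqref{eq:AB} have the form predicted by Mari\~no, Schiappa, and Weiss~\cite{MSW}. Mari\~no~\cite{Ma} computed such instantons as formal solutions of difference equations. Fixing the constant in a late-term formula by matching with an inner problem is a familiar device of exponential asymptotics~\cite{CKA}. Here we make this picture rigorous by truncation and positivity, and we do so on a whole torus of parameters, which is what gives individual coefficients.

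\section{Large order behavior: proofs}\label{sec:proofs}

This Section proves Theorem~\ref{thm:lattice}. We denote the given point of $\cU$ by $t^0$. Unless another argument is shown, $s_c$, $U_c$, and $c_0$ refer to $t^0$. We write
\[
t=t^0e^{i\phi},\qquad\hbar=he^{i\psi},\qquad \sd=s_c-|s|,
\]
and we let $\vartheta$ be the distance from $(\psi,\phi)$ to the origin of the torus. Moduli and inequalities of vectors and operators are understood entrywise. The positive constants $c,C$ are locally uniform in $t^0$.

\subsection{Technical lemmata}
For an interval $I\subset\Z$ let $\partial I$ be the set of sites outside $I$ within distance $J$ of it.

\begin{lemma}\label{lem:compare}
Let $\eta>0$ be small. Let $\cK\ge0$ be an operator dominated by the linearization of $\Phi$ at the constant point $(s_c,t^0,U_c-\eta\mathbf1)$. Let $v$ be bounded, with $|v|\le\cK|v|+F$ on $I$.
\begin{enumerate}[(a)]
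\item If $S\ge0$, $S\ge\cK S+F$ on $I$, and $S\ge|v|$ on $\partial I$, then $|v|\le S$ on $I$.
\item We have $|v_n|\le C\eta^{-1}\sup F+Ce^{-c\sqrt\eta\,\operatorname{dist}(n,\partial I)}\sup_{\partial I}|v|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Phi$ is not affine and $\rho_\xi(s_c,0)=0$, the Perron eigenvalue of the dominating symbol is at most $1-c\eta+C\eta|\xi|+C\xi^2$. This is at most $1-c\eta/2$ for $|\xi|\le c'\sqrt\eta$. Taking $\xi=0$, we see that $\cK$ is a strict contraction in a sup norm. Applying this to $(|v|-S)_+$ gives (a). For (b), take for $S$ a combination of the Perron vectors times $e^{\xi n}$, with $\xi=0,\pm c'\sqrt\eta$.
\end{proof}

The constant in the theorem comes from the following result of Kapaev~\cite[Section~2]{Ka}, which we state after rescaling. The Painlev\'e~I equation $\sy''=\frac12(\sy^2-X)$ has solutions $\sy_\pm$ with $\sy_\pm=\sqrt X+O(X^{-2})$ for large $X$ in the sectors $-\pi/5\le\pm\arg X\le\pi/2$. For $|\arg X|\le\pi/5$,
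\begin{equation}\label{eq:Kapaev}
\sy_+-\sy_-\sim i\sqrt{\frac3{2\pi}}\;\mathsf e(X),\qquad \mathsf e(X)=X^{-1/8}e^{-\frac45X^{5/4}} .
\end{equation}

Fix a smooth convex function $\chi_1$ with $\chi_1(w)=0$ for $w\le-1$ and $\chi_1(w)=w$ for $w\ge1$. Put $\chi(w)=\Omega\,\chi_1(w/\Omega)$, where $\Omega$ is a large constant.

\begin{lemma}\label{lem:PI}
For $\Re X_0\ge\Omega-1$ the equation $\sy''=\frac12\bigl(\sy^2-X_0-\chi(w)\bigr)$ has a solution $\sy(w;X_0)$ on the real line, with $|\sy-\sqrt{X_0+\chi}|\le C/\Omega$. The limit
\[
\Theta(X_0)=\lim_{w\to+\infty}\frac{\sy(w-1;X_0+1)-\sy(w;X_0)}{\mathsf e(X_0+w)}
\]
exists, and $\int_{\Omega-i\infty}^{\Omega+i\infty}\Theta\,dX_0=i\sqrt{3/2\pi}$.
\end{lemma}

\begin{proof}
Put $X=X_0+\chi(w)$ and $\sy=\sqrt X+z$. Then $z''-\sqrt X\,z=\frac12z^2-(\sqrt X)''$. Since $\Re\sqrt X\ge\sqrt{|X_0|/2}$, the maximum principle bounds the inverse of $\partial_w^2-\sqrt X$ in the sup norm by $C|X_0|^{-1/2}$. As $(\sqrt X)''=O(\Omega^{-1}|X_0|^{-1/2})$, the contraction principle gives a solution $z=O(\Omega^{-1}|X_0|^{-1})$, holomorphic in $X_0$.

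Let $\pm\Im X_0\ge0$ and $w\ge\Omega$. Then $v=\sy-\sy_\pm(X_0+w)$ is bounded and solves $v''=(\sy_\pm+v/2)v$. Hence $|v|\le C\Omega^{-1}e^{\Omega-w}$, and the coefficient of this linear equation differs from $\sqrt X$ by a function with small integral. By the Liouville--Green theorem~\cite[Chapter~6]{Ol}, $v/\mathsf e(X)$ has a limit $\mathsf c_\pm(X_0)$, and $|\mathsf c_\pm|\le C/|\mathsf e(X_0+\Omega)|$. This bound tends to zero as $\Im X_0\to\pm\infty$ with $\Re X_0$ bounded, because then $\Re X_0^{5/4}\to-\infty$.

By~\eqref{eq:Kapaev} both limits $\mathsf c_\pm$ exist for all $X_0$, they are holomorphic, and $\mathsf c_--\mathsf c_+=i\sqrt{3/2\pi}$. Now $\Theta(X_0)=\mathsf c_+(X_0+1)-\mathsf c_+(X_0)$. By Cauchy's theorem its integral is $\mathsf c_+(+i\infty)-\mathsf c_+(-i\infty)=i\sqrt{3/2\pi}$.
\end{proof}

\subsection{Truncation}
Put $\sd_*=(h/c_0)^{4/5}$ and $\epsilon=h/\sd_*$. Thus $h\asymp\epsilon^5$ and $\sd_*\asymp\epsilon^4$. For large real $N$ define $h=h(N)$ by
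\[
hN=s_c-\Omega\,\sd_* .
\]
Let $\lambda_N$ be the odd function with $\lambda_N(n)=N-\epsilon^{-1}\chi\bigl(\epsilon(N-n)\bigr)$ for $n\ge0$. It equals $n$ for $|n|\le N-\Omega/\epsilon$, and $|\lambda_N|\le N$. Hence the tree expansion of $U^N=U[\hbar\lambda_N]$ converges absolutely for $|\hbar|\le h(N)$, and
\begin{equation}\label{eq:gap}
|U^N|\le U(s_c-\Omega\sd_*)\le U_c-c\,\epsilon^2\mathbf1 .
\end{equation}
We let $N$ run through a sequence $N_0<N_1<\cdots$ with $N_0$ large and $N_{i+1}=N_i+1/\epsilon(N_i)$. We write $N^-$ for the predecessor of $N$. From now on $|\hbar|=h=h(N)$.

\begin{lemma}\label{lem:approx}
Let $\lambda$ be $\lambda_N$ or $\lambda_{N^-}$, and let $s=\hbar\lambda(n)$. If $\Omega$ is large, then for all $\psi,\phi,n$
\[
U[\hbar\lambda]_n=U(s)+\hbar\lambda'(n)U_1(s)+O(h^2\sd^{-2}),
\]
with a constant independent of $\Omega$.
\end{lemma}

\begin{proof}
On the set $|s|\le s_c$, $|t|=t^0$, assumption (A2) gives $|U(s)|<U_c$ except at $(s_c,t^0)$. So away from that point $1-M(s,0)$ is invertible, and $U,U_1$ are holomorphic. Near that point $|\zeta|\ge\sd$, since $|s_c(t)|\ge s_c$. Hence $U'$ and $U_1$ are $O(\sd^{-1/2})$, and $U''$ and $U_1'$ are $O(\sd^{-3/2})$. Also $|\lambda''|\le Ch/\sd$. Therefore $\tilde U=U(s)+\hbar\lambda'U_1(s)$ solves~\eqref{eq:system} with error $O(h^2\sd^{-3/2})$.

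The linearization $\tilde\cM$ along $\tilde U$ has coefficients bounded in modulus by $m_j(|s|)+O(h\sd^{-1/2})$, taken at $t^0$. Consider the weight $T_n=\sd^{-2}\,\br(|s|,\eta)$, where $\eta=\partial_n\log\sd^{-2}=O(h/\sd)$. Then
\[
|\tilde\cM|\,T\le\bigl(\rho(|s|,\eta)+O(h\sd^{-1/2}+h^2\sd^{-2})\bigr)T\le(1-c\sqrt\sd)\,T,
\]
because $\rho(|s|,\eta)\le1-c\sqrt\sd+C\sqrt\sd\,|\eta|+C\eta^2$ and $h^2\sd^{-5/2}\le C\Omega^{-5/2}$. So $(1-\tilde\cM)^{-1}$ sends errors $O(h^2\sd^{-3/2})$ to $O(h^2\sd^{-2})$. The quadratic terms are $O(h^4\sd^{-4})$, which is a small multiple of $h^2\sd^{-3/2}$. The contraction principle now gives a solution $\tilde U+O(h^2\sd^{-2})$. Its modulus is at most $U_c-c\epsilon^2\mathbf1$, so by~\eqref{eq:gap} and Lemma~\ref{lem:compare} it coincides with $U[\hbar\lambda]$.
\end{proof}

The difference $\Delta=U^N-U^{N^-}$ solves a linear equation
\[
\Delta=\cM\Delta+F^++F^- .
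\]
Here $\cM$ is the linearization of $\Phi$ averaged between the two solutions. The sources $F^\pm=O(\epsilon^4)$ are supported on $\pm n\ge N-(\Omega+2)/\epsilon$. Write $\Delta=\Delta^++\Delta^-$ accordingly. By~\eqref{eq:gap}, Lemma~\ref{lem:compare} applies to $\cK=|\cM|$ with $\eta\asymp\epsilon^2$, and it gives $|\Delta^\pm|\le C\epsilon^2$. Between the sources, Lemma~\ref{lem:approx} shows that the coefficients of $\cM$ are
\begin{equation}\label{eq:Mcoef}
m_j(s)+\hbar m_j^{(1)}(s)+O(h^2\sd^{-2}),\qquad s=\hbar n.
\end{equation}
It suffices to study $\Delta^+$, since $\Delta^-$ is $\Delta^+$ for the reflected system at $-\hbar$.

\subsection{The upper bound}
Choose $\delta_0>0$ so small that the WKB data continue analytically to $-2\delta_0s_c\le s\le0$. Let $n_0=-\delta_0N$ and $n_1=N-2\Omega/\epsilon$, rounded to integers.

\begin{lemma}\label{lem:super}
For $\Omega$ large there are vectors $S^0_n$, zero for $n<n_0$, such that
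\[
S_n^0\asymp\sd^{-1/8}\exp\Bigl(-\frac1h\int_{hn}^{s_c}\xi(|s|)\,ds\Bigr)\mathbf1\qquad(n_0\le n\le n_1+J).
\]
There is also $S\ge S^0$, with $S\asymp S^0$ for $n\ge-J$, such that for all $\psi,\phi$ and $n\le n_1$
\begin{equation}\label{eq:super}
(1-|\cM|)S\ge c\,h^{3/2}\sd^{-11/8}S^0+c\,\epsilon^{-1}\|S^0_{n_0}\|\,\mathbf1 .
\end{equation}
For $N/3\le n\le2N/3$ the inequality $\cK S\le S$ also holds for the majorant $\cK$ of $|\cM|$ with coefficients $m_j(hn)+Ch$.
\end{lemma}

\begin{proof}
All data are taken at $t^0$ and $s=hn$. Let $\tilde\bv$ solve $(1-M)\tilde\bv=(M_\xi-\rho_\xi)\bv$ with $\bl\tilde\bv=0$. With a constant $K$, put
\begin{gather*}
\mathsf g(s)=K(s_c-s)^{1/4}-h^{1/2}(s_c-s)^{-5/8},\\
S^0_n=\exp\Bigl(\mathsf g(s)-\frac1h\int_s^{s_c}\xi(|s'|)\,ds'\Bigr)\bigl(\bv(|s|)+h\bv_1(|s|)+h\mathsf g'(s)\tilde\bv(|s|)\bigr).
\end{gather*}
The function $\mathsf g$ is bounded, and the two corrections have relative size $O(h/\sd)$.

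By~\eqref{eq:Mcoef} the coefficients of $|\cM|$ are at most $m_j(|s|)+O(h\sd^{-1/2}+h^2\sd^{-2})$. Apply this majorant to $S^0$. By~\eqref{eq:transport} and Taylor's formula, the result is at most
\[
\bigl(1+h\,\mathsf g'\rho_\xi+Ch\sd^{-1/2}+C_Kh^2\sd^{-2}\bigr)S^0\qquad(n\ge n_0),
\]
where $C$ does not depend on $K$. For $n\le J$ we use only that the functions of $|s|$ are Lipschitz, and the resulting error is part of the term $Ch\sd^{-1/2}$. Since $\rho_\xi\asymp\sd^{1/4}$,
\[
-h\,\mathsf g'\rho_\xi\ge c\bigl(Kh\sd^{-1/2}+h^{3/2}\sd^{-11/8}\bigr).
\]
We first choose $K$ to absorb $Ch\sd^{-1/2}$. Then we choose $\Omega$ to absorb $C_Kh^2\sd^{-2}$, using $h\sd^{-5/4}\le C\Omega^{-5/4}$.

For $n<n_0$ the cutoff produces an error $O(\|S^0_{n_0}\|)$. We put $S=S^0+\epsilon^{-3}\|S^0_{n_0}\|\,\br(s_c-\Omega\sd_*,0)$. By~\eqref{eq:gap} the added vector supplies the last term of~\eqref{eq:super}. It is exponentially smaller than $S^0_n$ for $n\ge-J$.
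\end{proof}

We now fix $\Omega$. For small $\vartheta$ put
\[
X_0=\frac{s_c(t)-\hbar N}{\sd_*},\qquad w=\epsilon(N-n).
\]
Then $s_c(t)-\hbar\lambda_N(n)=\sd_*\bigl(X_0+e^{i\psi}\chi(w)\bigr)$ for $n\ge0$. The terms of $X_0$ linear in $(\psi,\phi)$ are imaginary. Hence $\Re X_0=\Omega+o(1)$ when $\vartheta\le N^{-3/7}$.

\begin{lemma}\label{lem:upper}
For $|n|\le J$ we have $|\Delta^+_n|\le Ch^{1/2}e^{-\cA(t^0)/h}\,e^{-cN\vartheta^2}$. If $\vartheta\le N^{-3/7}$, the bound holds with the extra factor $e^{-c|X_0|^{1/4}}$.
\end{lemma}

\begin{proof}
Near $n_1$ we have $|\Delta^+|\le C\epsilon^2\le Ch^{1/2}S$, since $S\asymp\epsilon^{-1/2}\mathbf1$ there. Suppose that $\vartheta\le N^{-3/7}$ and $|X_0|$ is large. For $\Omega\le w\le4\Omega$, equation~\eqref{eq:sqrt} and Lemma~\ref{lem:approx} bound $|U^N|$ and $|U^{N^-}|$ by $U_c-c\epsilon^2|X_0|^{1/2}\mathbf1$. Here we use $\Re\sqrt\zeta\ge c\sqrt{|\zeta|}$ and $|U_c(t)|=U_c+O(\vartheta^2)$. Lemma~\ref{lem:compare}(b) on the interval $\Omega+2\le w\le3\Omega$ then improves the bound near $n_1$ by the factor $e^{-c|X_0|^{1/4}}$.

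Let $\mathsf m(j)$ be the supremum of $|\Delta^+_n|/S_n$ over all components and all $n\le j$. By Lemmata~\ref{lem:compare}(a) and~\ref{lem:super}, for $j\le n_1$ the number $\mathsf m(j)$ is at most the maximum of this ratio over $j<n\le j+J$. So $\mathsf m(n_1)$ is bounded by $Ch^{1/2}$, times the factor just found when it applies.

Now let $N/3\le n\le2N/3$. By (A2), $|U(\hbar n,t)|\le(1-c\vartheta^2)\,U(hn,t^0)$. As $\Phi$ is not affine, we may multiply one positive entry of the majorant $\cK$ of Lemma~\ref{lem:super} by $1-c\vartheta^2$. Suppose that $|\Delta^+|\le\mathsf mS$ near $n$. One application of $|\Delta^+|\le\cK|\Delta^+|$ improves this by a factor $1-c\vartheta^2$ in one component. By irreducibility, a bounded number of further applications improves all components, with a smaller $c$. Thus $\mathsf m(j)\le(1-c\vartheta^2)\,\mathsf m(j+J')$ in this range, for a constant $J'$. Iterating this inequality of the order of $N$ times proves the lemma.
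\end{proof}

\subsection{The leading term}
\begin{lemma}\label{lem:limit}
Let $N\to\infty$ with $\vartheta=O(N^{-1/2})$, and let $X_0$ tend to a finite limit, which we again call $X_0$. Then for $|n|\le J$
\[
\Delta_n^+=\Theta(X_0)\,\hbar^{1/2}e^{-\cA(t)/\hbar}\,e^{n\xi(0)}\bv(0)+o\bigl(h^{1/2}e^{-\cA(t^0)/h}\bigr).
\]
\end{lemma}

\begin{proof}
\emph{The critical region.} We claim that, locally uniformly in $w$,
\begin{equation}\label{eq:inner}
U^N_n=U_c(t)-\sqrt{\sd_*}\;\sy(w;X_0)\,\bb+o(\epsilon^2).
\end{equation}
Insert $\tilde U=U_c(t)-\sqrt{\sd_*}\,\bigl(\sy\,\bb+\epsilon\sy'\,\bb_1+\epsilon^2\bb_2(w)\bigr)$ into~\eqref{eq:system}, and expand at the critical point $(s_c(t),t)$. The terms of order $\epsilon^2$ cancel because $M\bb=\bb$. The terms of order $\epsilon^3$ can be cancelled by a choice of $\bb_1$, because $\rho_\xi=0$. The terms of order $\epsilon^4$ can be cancelled by a choice of $\bb_2$ exactly when an equation $\sy''=k_1\sy^2-k_2(X_0+\chi)$ holds.

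Comparison with~\eqref{eq:sqrt} gives $k_1=k_2$. Linearizing at a constant solution and comparing with~\eqref{eq:xi} gives $k_1=\frac12$ at $t=t^0$, because $\epsilon^2=c_0^2\sqrt{\sd_*}$. So $\tilde U$ has error $o(\epsilon^4)$ on each interval $|w|\le T$.

As $\Re\sy\ge1$, we have $|\tilde U|\le U_c-c\epsilon^2\mathbf1$ on that interval. By Lemma~\ref{lem:approx}, $U^N-\tilde U=O(\epsilon^2\sqrt T)$ at its ends. Lemma~\ref{lem:compare}(b) gives
\[
|U^N-\tilde U|\le o(\epsilon^2)+C\epsilon^2\sqrt T\,e^{-c(T-|w|)}.
\]
Since $T$ is arbitrary, \eqref{eq:inner} follows. The same argument applies to $U^{N^-}$, with $\sy(w-1;X_0+1)$.

\emph{Matching.} By Lemma~\ref{lem:compare}(b), $\Delta^-$ is negligible in this region. By~\eqref{eq:xi} and~\eqref{eq:norm}, $\hbar^{1/2}\Psi_n\sim\sqrt{\sd_*}\,\mathsf e(X_0+w)\,\bb$ for fixed $w\ge2\Omega$. Hence, on the sites next to $w=T$,
\begin{equation}\label{eq:match}
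\bigl|\Delta^+-\Theta\,\hbar^{1/2}\Psi\bigr|\le\varepsilon_T\,h^{1/2}|\Psi|
\end{equation}
for large $N$, where $\varepsilon_T\to0$ as $T\to\infty$.

\emph{Propagation.} The matrix $M(s,\xi(s))$ at complex $s,t$ has the eigenvalue $1$, and it is dominated by $M(|s|,\Re\xi(s))$ at $t^0$. Therefore $\Re\xi(s,t)\ge\xi(|s|,t^0)$. Integrating this inequality from $n$ to $n_1$ gives $|\Psi|\le CS^0$ on $[n_0,n_1]$.

Set $\Psi_n=0$ for $n<n_0$. By~\eqref{eq:Mcoef}, for $w\ge T$,
\[
|(1-\cM)\Psi|\le Ch^2\sd^{-2}S^0+C\|S^0_{n_0}\|\mathbf1\le CT^{-5/8}\,(1-|\cM|)S,
\]
where the last step is~\eqref{eq:super}. By~\eqref{eq:match} and Lemma~\ref{lem:compare}(a),
\[
|\Delta^+-\Theta\hbar^{1/2}\Psi|\le C(\varepsilon_T+T^{-5/8})\,h^{1/2}S\qquad(w\ge T).
\]
Now take $|n|\le J$, let $N\to\infty$, and then let $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lattice}}
Let $f^N$ be the value of the observable on $U^N$. Only finitely many trees contribute to $f_{k,\alpha}$, so
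\[
f_{k,\alpha}=[\hbar^kt^\alpha]f^{N_0}+\sum_{N>N_0}[\hbar^kt^\alpha]\bigl(f^N-f^{N^-}\bigr).
\]
The first term is $O(C^k(t^0)^{-\alpha})$, which is negligible. We write each other term as a Cauchy integral over $|\hbar|=h(N)$, $|t|=t^0$. The difference $f^N-f^{N^-}$ is a linear form in the $\Delta_j$ with bounded $|j|$, and we may assume $|j|\le J$. Its coefficients are bounded, and they tend to $\partial f/\partial U_j$ as $h,\phi\to0$. Consider the part coming from $\Delta^+$.

Put $\delta h=\sd_*/N$. This is asymptotic to $h(N^-)-h(N)$, and $d\hbar=-\delta h\,dX_0$ at fixed $t$. By Lemma~\ref{lem:upper} the $N$-th term is at most
\[
C\,\delta h\;h^{(r-1)/2-k}\,e^{-\cA/h}\,(t^0)^{-\alpha}.
\]
This bound is unimodal in $h$, with a Gaussian peak of relative width $k^{-1/2}$ at $h=\cA/k$, whereas $\delta h/h\asymp k^{-4/5}$ near the peak. We therefore use the variables
\[
h=\frac{\cA}{k}\Bigl(1+\frac\eta{\sqrt k}\Bigr),\qquad \phi=\frac\varphi{\sqrt k},\qquad \Im X_0 .
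\]
By the above bound and Lemma~\ref{lem:upper}, the region where one of $\eta,\varphi,\Im X_0$ exceeds $T$ in modulus contributes a fraction of the claimed order of magnitude that tends to zero as $T\to\infty$.

In the remaining region Lemma~\ref{lem:limit} applies, and $\psi=\arg s_c(t)+O(k^{-4/5})$. Put $\omega=\cA(t)/\hbar$. Then $\omega/k=1-(\eta+i\ell(\varphi))/\sqrt k+o(k^{-1/2})$ for a real linear form $\ell$. Using the hypothesis on $\alpha$, we get
\begin{equation}\label{eq:gauss}
\hbar^{-k}e^{-\cA(t)/\hbar}t^{-\alpha}=\omega^ke^{-\omega}\cA(t)^{-k}t^{-\alpha}
\sim\frac{k^ke^{-k}}{\cA^k(t^0)^{\alpha}}\;e^{-\frac12(\eta+i\ell(\varphi))^2-\frac12\varphi^{T}\Sigma\varphi}.
\end{equation}
Since $\Theta\not\equiv0$, Lemmata~\ref{lem:upper} and~\ref{lem:limit} bound the modulus of the last exponential by $Ce^{-c|\varphi|^2}$. Hence $\Sigma$ is positive definite.

The limit in~\eqref{eq:gauss} does not depend on $X_0$. By Lemma~\ref{lem:PI}, the integral over $X_0$, together with the remaining factors, gives $\beta_+(f)\,h^{-1/2}\,\delta h/2\pi$. The sum over $N$ is a Riemann sum in $\eta$, and the $\eta$-integral equals $\sqrt{2\pi}$ for every $\varphi$. The $\varphi$-integral gives $((2\pi k)^r\det\Sigma)^{-1/2}$. As $\sqrt{2\pi}\,k^{k-1}e^{-k}\sim\Gamma(k-\frac12)$, we obtain the term with $\beta_+$. The part coming from $\Delta^-$ gives the term with $(-1)^k\beta_-$.

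All estimates are locally uniform in $t^0$, so the argument applies along any convergent sequence of points $t^0$. This completes the proof. \qed

\section{The spectral curve and applications}\label{sec:curve}

We apply Theorem~\ref{thm:lattice} to the core of the string equations. Assumptions (A1) and (A2) hold by Proposition~\ref{prop:core}. The two definitions of $\cU$ agree: differentiation along a rescaling of $Q$ gives $\rho(0,0)<1$ in the interior of the domain of convergence, and the converse follows from the implicit function theorem. Throughout this Section $\sigma\equiv s$ unless stated otherwise, and a dot denotes $z\partial_z$.

\subsection{Linear response and the node}
We consider solutions $\delta\sigma_n=\iota e^{\xi n}$, $\delta U_n=e^{\xi n}\mathbf u$ of the linearized equations, of two kinds. If $\rho(s,\xi)<1$, there is a unique one with $\iota=1$. If $\rho(s,\xi)=1$, there is one with $\iota=0$ and $\mathbf u$ the Perron vector. In both cases $\mathbf u$ is positive.

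The variations of $Y,L,\bar L$ are $\operatorname{diag}(e^{\xi n})$ times non-zero series $\delta y,\delta L,\delta\bar L$ in $z=\Lambda$ with non-negative coefficients. Put $\nabla f(z)=f(e^\xi z)-f(z)$. Linearizing~\eqref{eq:comm}, we get
\begin{equation}\label{eq:lin}
\begin{aligned}
\delta y\,\nabla L-\delta L\,\nabla y&=\iota(1-e^{-\xi})\,L(e^\xi z),\\
\delta\bar L\,\nabla y-\delta y\,\nabla\bar L&=\iota(1-e^{-\xi})\,\bar L(z).
\end{aligned}
\end{equation}
The series $L$ and $\delta L$ converge for $|z|>z_B$, and $\bar L$ and $\delta\bar L$ converge for $|z|<z_A$. For a polynomial $G$ we have $z_B=0$ and $z_A=\infty$. Otherwise $z_B$ and $z_A$ are positive poles of $L$ and $\bar L$.

\begin{proposition}\label{prop:node}
Assumption (A3) holds. For $0\le s<s_c$ the node exists, and
\[
z_B<z_1<z_2<z_A,\qquad \xi(s)=\log\frac{z_2}{z_1},\qquad \cA(s)=\int_{z_1}^{z_2}y\,dx .
\]
\end{proposition}

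\begin{proof}
The function $y$ is strictly convex in $\log z$ and tends to infinity at both ends. So for each $\xi\ne0$ there is a unique pair $0<z_1<z_2$ with $y(z_1)=y(z_2)$ and $z_2/z_1=e^{|\xi|}$.

Let $\xi>0$ and $\rho(s,\xi)\le1$. If $G$ has poles, then $\nabla L<0$ just to the right of $z_B$. By~\eqref{eq:lin}, $\nabla y<0$ there, so $z_1>z_B$. The second identity gives $z_2<z_A$ in the same way. Evaluating~\eqref{eq:lin} at $z_1$, we find $L(z_2)>L(z_1)$ if $\rho<1$, and $L(z_2)=L(z_1)$ if $\rho=1$. For $\xi<0$ all signs in this argument are reversed, and the conclusions are the same.

These conclusions fail for large $|\xi|$. If $G$ has poles, this is because $z_1\to0$. If $G$ is a polynomial, then $L(z_1)\asymp y^{m-1/\deg Q}$ and $L(z_2)\asymp y^{1/\deg P}$, and we use~\eqref{eq:nondeg}. Hence $\rho(s,\cdot)=1$ has a root on each side of zero. The modulus of each root is the least $|\xi|$ with $L(z_1)=L(z_2)$. This proves (A3) and the claims on the node.

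Divide the first identity in~\eqref{eq:lin} by $\xi$ and let $\xi\to0$. This gives $\partial_sx\,\dot y-\partial_sy\,\dot x=1$. Therefore $\partial_s\int_{z_1}^{z_2}y\,dx=-\log(z_2/z_1)$, the boundary terms cancelling at a node. The integral vanishes at $s_c$ (see the beginning of the proof of Proposition~\ref{prop:amp}), so it equals $\cA(s)$.
\end{proof}

\subsection{The amplitude}
Let $\mathcal X(\xi')$ be the variation of $\log R_0$ for $\iota=1$ and frequency $\xi'$. Define
\[
\cR=\lim_{\xi'\uparrow\xi(s)}(\xi(s)-\xi')\,\mathcal X(\xi'),\qquad \cJ=\dot x(z_1)\dot y(z_2)-\dot x(z_2)\dot y(z_1).
\]
We have $\cR>0$, since $1$ is a simple eigenvalue of $M$ and $\rho_\xi>0$ at $\xi(s)$.

\begin{lemma}\label{lem:res}
For the solution with $\iota=0$ and $\xi=\xi(s)$ we have
\begin{equation}\label{eq:null}
\frac{\delta y}{\nabla y}=\frac{\delta L}{\nabla L}=\frac{\delta\log R_0}{(e^\xi-1)\bigl((z/z_1)^\gamma-1\bigr)}.
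\end{equation}
Moreover, $\cR\,\cJ=4\gamma\sinh^2(\xi/2)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:lin} the ratios $\delta y/\nabla y$, $\delta L/\nabla L$, and $\delta\bar L/\nabla\bar L$ are one rational function of $z^\gamma$. Now $\nabla L/z$ is $e^\xi-1$ minus a series in $z^{-j}$, $j\ge2$, with non-negative coefficients, and it vanishes at $z_1$. The exponents $j$ that occur have greatest common divisor $\gamma$, by Proposition~\ref{prop:core} and~\eqref{eq:nondeg}. So the zeros of $\nabla L$ in $|z|\ge z_1$ are simple and are given by $z^\gamma=z_1^\gamma$. Similarly, $z\nabla\bar L$ has no zeros in $|z|<z_1$. Our function vanishes at infinity, and at zero it equals $-\delta\log R_0/(e^\xi-1)$. This proves~\eqref{eq:null}.

As $\xi'\uparrow\xi$, the solution with $\iota=1$, multiplied by $\xi-\xi'$, tends to a solution with $\iota=0$ and $\delta\log R_0=\cR$. Along the pairs with $y(z_1)=y(z_2)$ and $z_2/z_1=e^{\xi'}$, the derivative of $\log L(z_2)-\log L(z_1)$ at $\xi'=\xi$ is $-\cJ/(\dot y(z_2)-\dot y(z_1))$. Evaluating~\eqref{eq:lin} at $z_1$ and passing to the limit, we get
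\[
\delta y(z_1)\,\cJ=(1-e^{-\xi})\bigl(\dot y(z_2)-\dot y(z_1)\bigr).
\]
By~\eqref{eq:null}, $\delta y(z_1)=\cR\,(\dot y(z_2)-\dot y(z_1))/(\gamma(e^\xi-1))$. The claim follows.
\end{proof}

\begin{proposition}\label{prop:amp}
At $s=0$ we have $\beta_\pm(R_0)=4R\sinh^2(\xi/2)\,\cB$.
\end{proposition}

\begin{proof}
\emph{The cusp.} As $s\to s_c$, both $z_1$ and $z_2$ tend to the minimum point $z_c$ of $y$. In the limit, \eqref{eq:lin} with $\iota=0$ becomes $\delta y\,\dot L=\delta L\,\dot y$ and $\delta\bar L\,\dot y=\delta y\,\dot{\bar L}$. As in Proposition~\ref{prop:node}, this gives $z_B<z_c<z_A$ and $\dot L(z_c)=\dot{\bar L}(z_c)=0$ at $s=s_c$.

Write $\log R=\log R_c-b\sqrt\zeta+O(\zeta)$. For small $\zeta$ and $|\xi'|<\xi$ we have $\mathcal X(\xi')\sim\mathrm{const}/(\xi^2-\xi'^2)$, and $\mathcal X(0)=\partial_s\log R$. Hence
\begin{equation}\label{eq:Rlim}
\cR\sim\frac{b\,\xi}{4\sqrt\zeta},\qquad\text{and so}\qquad \cJ\asymp\xi^3 .
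\end{equation}
Let $f$ be $x$ or $y$, and let $f_c$ be the same function at $s_c$. By~\eqref{eq:sqrt} and the limit of~\eqref{eq:null},
\[
f=f_c-b\sqrt\zeta\,\frac{\dot f_c}{(z/z_c)^\gamma-1}+O(\zeta)
\]
near $z_c$. Let $f_2$ and $f_3$ be the second and third derivatives of $f_c$ in $\log z$ at $z_c$, and let $\theta=\log(\sqrt{z_1z_2}/z_c)$. Since $y_2>0$, the equation $y(z_1)=y(z_2)$ gives $\theta=O(\sqrt\zeta)$. The two equations $f(z_1)=f(z_2)$ then read
\[
f_2\Bigl(\theta+\frac{b\sqrt\zeta}2\Bigr)+f_3\Bigl(\frac{\xi^2}{24}-\frac{b\sqrt\zeta}{2\gamma}\Bigr)=O(\zeta).
\]
The vectors $(x_2,x_3)$ and $(y_2,y_3)$ are linearly independent. Otherwise some combination $\dot x-\lambda\dot y$ would be $O(\xi^3)$ at $z_1$ and $z_2$, giving $\cJ=O(\xi^4)$, contrary to~\eqref{eq:Rlim}. We conclude that
\begin{equation}\label{eq:c0}
\xi^2\sim12\,b\sqrt\zeta/\gamma .
\end{equation}

\emph{A conservation law.} The action $\mathcal S$ of Lemma~\ref{lem:comm} involves the diagonals with offsets at most $\deg P$. Extend the two WKB solutions $\Psi_\pm$ to those of them outside the core by their linearized equations. The Hessian $\mathcal H$ of $\mathcal S$ along $U+\hbar U_1$ is a symmetric difference operator. It satisfies $\mathcal H\Psi_\pm=O(\hbar^2)e^{\mp\cA(s)/\hbar}$ on compact subsets of $(0,s_c)$.

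Let $H(\xi)=H(-\xi)^T$ be the leading symbol of $\mathcal H$, and let $\varphi(s)$ be a test function. By symmetry, $\sum_n\Psi_-^T[\mathcal H,\varphi]\Psi_+=O(\hbar)$. As $\hbar\downarrow0$ this sum tends to $\int\varphi'\,\bv_-^TH_\xi\bv_+\,ds$. So $\bv_-^TH_\xi\bv_+$ does not depend on $s$.

Let $\ell$ be the gradient of $\log R_0$. Since $\partial\mathcal S/\partial\sigma_n=-\log R_n$, we have $\mathcal X(\xi')=\ell\,H(\xi')^{-1}\ell^T$. Taking the residue,
\[
\cR=-\frac{(\ell\bv_+)(\ell\bv_-)}{\bv_-^TH_\xi\bv_+}.
\]
Thus $(\ell\bv_+)(\ell\bv_-)/\cR$ is constant in $s$. By~\eqref{eq:norm}, \eqref{eq:Rlim}, and~\eqref{eq:c0}, its limit at $s_c$ is $\lim4b\sqrt\zeta/\xi^2=\gamma/3$. Therefore
\[
\beta_+(R_0)\,\beta_-(R_0)=\frac{\gamma}{2\pi}\,R^2\,\cR .
\]

\emph{Parity.} By Proposition~\ref{prop:tau} the observable $R_0$ is even in $\hbar$. Theorem~\ref{thm:lattice} for odd $k$ gives $\beta_+(R_0)=\beta_-(R_0)$. Both are positive. It remains to use Lemma~\ref{lem:res} and to note that~\eqref{eq:AB} reads $\cB=\gamma/\bigl(2\sinh(\xi/2)\sqrt{2\pi\cJ}\bigr)$.
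\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The statements on the node, on $\cA$, $\cB$, and on $\Sigma$ are proved above.

\subsubsection{The maximum point}
The set $\cU$ is convex in $\log t$ by H\"older's inequality, and $-\log\cA$ is strictly convex. So there is at most one maximum point. We show that one exists, in a compact set that depends only on $\varepsilon$.

By (A3) the dependency graph has a cycle with positive total shift. The weight of this cycle at $s=0$ is at least a fixed monomial in $t$, up to a constant. Hence $\xi(s)\le\xi(0)\le C(1+\|\log t\|)$, and
\begin{equation}\label{eq:Abound}
\cA\le C\,s_c\,(1+\|\log t\|).
\end{equation}
If $t$ tends to a positive point of the boundary of $\cU$, then $s_c\to0$. Indeed, otherwise $\rho(s,0)\le1$ at the limit point for some $s>0$, so $\rho(0,0)<1$ there. Thus $\cA\to0$ at such points.

To control infinity, take $s=s_c$ and $z=z_c$. As $\dot L(z_c)=0$, the terms of $L(z_c)$ define a centered distribution on the integers $\le1$. It gives mass at least $\frac12$ to $\{0,1\}$. Since $P(L)_0=Q(\bar L)_0$ by Proposition~\ref{prop:tau}, we get $p_jL^j\le2^jP(L)_{\ge0}\le2^jy$. Similarly $q_j\bar L^j\le2^jy$. So the numbers $\tilde p_j=p_jL^j/(1+y)$ and $\tilde q_j=q_j\bar L^j/(1+y)$ are bounded above. Using $s_c\le y$ and $L\bar L=G(y)$, we obtain
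\[
s_c^{2g}\,p_\mu q_\nu\le\tilde p_\mu\tilde q_\nu\,(1+y)^{2g+\ell(\mu)+\ell(\nu)}\,G(y)^{-d}.
\]
If $G$ is a polynomial, then $G(y)\asymp(1+y)^m$. Otherwise $y$ is bounded and $G(y)\ge1$, because $1+u_cy=A_cB_c>0$ at $z_c$. In both cases admissibility bounds the right hand side by $C^de^{-cd\,\Xi}$, where
\[
\Xi=\sum|\log\tilde p_j|+\sum|\log\tilde q_j|+\log G(y)\ge c\|\log t\|-C .
\]
Together with~\eqref{eq:Abound}, this shows that $(\cA^{2g}p_\mu q_\nu)^{1/d}$ tends to zero as $t$ leaves the compact subsets of $\cU$, uniformly over admissible triples. At a fixed point of $\cU$ it is bounded below. This proves the claim.

Write $p_\mu q_\nu=t^\alpha$. At the maximum point $\alpha=-2g\,\partial\log\cA$. In particular, $d=-2g\,D\cA/\cA$.

\subsubsection{The coefficient}
Suppose that two observables satisfy $\tilde f=\hbar Df$. Comparing their coefficients by Theorem~\ref{thm:lattice}, for both parities of $k$, gives $\beta_+(\tilde f)=-D\cA\cdot\beta_+(f)$. By Proposition~\ref{prop:tau},
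\[
\hbar DR_0=R_0(\Pi_1-\Pi_0),\qquad \hbar D\Pi_0=E_0-E_{-1}.
\]
Hence
\[
-D\cA\cdot\beta_+(R_0)=R\,(e^\xi-1)\,\beta_+(\Pi_0),\qquad -D\cA\cdot\beta_+(\Pi_0)=(1-e^{-\xi})\,\beta_+(E_0).
\]
By Proposition~\ref{prop:amp}, $\beta_+(E_0)=(D\cA)^2\cB$. As $E_0$ is even in $\hbar$, $\beta_-(E_0)$ has the same value.

The coefficient of $\hbar^{2g}t^\alpha$ in $E_0$ is $d^2H_g(\mu,\nu)$. Apply Theorem~\ref{thm:lattice} with $k=2g$. Since $(D\cA)^2/d^2=\cA^2/(2g)^2$ and $\Gamma(2g-\frac12)\sim(2g)^2\,\Gamma(2g-\frac52)$, we obtain~\eqref{eq:main}. \qed

\subsection{Applications}\label{sec:appl}

\subsubsection{Hypermaps, constellations, and the HCIZ integral}
Theorem~\ref{thm:main} applies in particular to the following families, with both profiles prescribed:
\begin{itemize}
\item hypermaps, or the two-matrix model, for $G=1+y$;
\item $m$-constellations, for $G=(1+y)^m$;
\item monotone double Hurwitz numbers, for $G=(1-y)^{-1}$, which are the coefficients of the free energy of the Harish-Chandra--Itzykson--Zuber integral~\cite{GGN}.
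\end{itemize}
Theorem~\ref{thm:lattice} allows us to keep the same point $t$ under bounded changes of $(k,\alpha)$. So for all weights~\eqref{eq:G} we get the ratio limits.

\begin{corollary}
Let $(g,\mu,\nu)$ be $\varepsilon$-admissible. Let $(g',\mu',\nu')$, with $|\mu'|=|\nu'|$, differ from it by a bounded change of the genus and of the multiplicities of the allowed parts. Then, at the point of Theorem~\ref{thm:main},
\[
\frac{H_{g'}(\mu',\nu')}{H_g(\mu,\nu)}\sim\Bigl(\frac{2g}{\cA}\Bigr)^{2(g'-g)}\frac{p_\mu q_\nu}{p_{\mu'}q_{\nu'}} .
\]
\end{corollary}

\subsubsection{An explicit example}
Let $G=(1-y)^{-1}$, $\cP=\cQ=\{1\}$, $p_1=1$, and $q_1=t$. Then~\eqref{eq:curve} gives
\[
A_1=R^{-1}-z,\qquad B_1=1-tR^2/z,\qquad R=1+2tR^3 .
\]
The node is given by $z_1z_2=tR$ and $z_1+z_2=1/R$. Evaluating~\eqref{eq:AB}, we obtain the following.

\begin{corollary}
The number of transitive monotone factorizations of the identity in $S_d$ into $2g-2+2d$ transpositions is
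\[
\bigl(1+o(1)\bigr)\,\frac{d!\;\Gamma(2g-\frac52)}{4\pi\sinh^2(\xi/2)\;\cA^{2g-5/2}\,t^d}\,
\sqrt{\frac{2+\cosh\xi}{8\pi^2g\,\Sigma\,\sinh\xi}},
\]
uniformly for $g/d$ in compact subsets of $(0,\infty)$. Here $\Sigma=-(t\partial_t)^2\log\cA$, and $\xi>0$, $t$, $\cA$ are determined by
\[
\frac{2g}d=\frac{\xi(2+\cosh\xi)}{\sinh\xi}-3,\qquad
t=\frac{(1+\cosh\xi)^2}{2(2+\cosh\xi)^3},\qquad
\cA=\xi-\frac{3\sinh\xi}{2+\cosh\xi}.
\]
\end{corollary}

\end{document}
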